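\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\y}{\mathbf y}
\newcommand{\Cond}{{\bf (C0)}}
\newcommand{\nm}[1]{\|#1\|_{*}}
\newcommand{\row}[1]{\|#1\|_{\mathrm{row}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}

\title[Random principal submatrices]{Local semicircle law and bulk universality for random principal submatrices of deterministic matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Random matrices, local semicircle law, bulk universality, pseudorandom matrices, Paley graphs}

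\begin{abstract}
We restrict a deterministic real symmetric $N\times N$ matrix $A$ to a uniformly random set of $n$ indices. Under four deterministic conditions on $A$, the main one being $\|A\|\le Nn^{-1/2-\eps}$, we prove that the submatrix obeys the local semicircle law in the bulk down to the scale $n^{-1+\delta}$. We also prove that its eigenvalue process at every fixed bulk energy converges to the sine process of the Gaussian orthogonal ensemble. The exponent $1/2$ is optimal, and no independence between entries is assumed. The results apply to Paley graphs, conference matrices and symmetric Hadamard matrices for $N^\eps\le n\le N^{1-\eps}$, and to induced subgraphs of pseudorandom regular graphs. They contain Wigner matrices with $4+\delta$ moments as a special case.
\end{abstract}

\maketitle

\section{Introduction and main result}

Let $A=[A_{ab}]_{a,b=1}^N$ be a deterministic real symmetric matrix, and let $S$ be a uniformly random subset of $[N]=\{1,\dots,N\}$ with $n$ elements. We study the eigenvalues $\lambda_1\le\dots\le\lambda_n$ of
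$$
W:=n^{-1/2}[A_{ab}]_{a,b\in S}
$$
as $n\to\infty$, where $N$ and $A$ depend on $n$. A typical example is the matrix of Legendre symbols $A_{ab}=\left(\frac{a-b}{N}\right)$ for a prime $N\equiv1\pmod 4$. Here the $n^2$ entries of $W$ are determined by $O(n\log N)$ random bits.

For $z=u+iv$ with $v>0$ put $R(z)=(W-z)^{-1}$ and $m_n(z)=n^{-1}\Tr R(z)$. Let $s(z)$ be the Stieltjes transform of the density $g_{sc}(x)=\frac1{2\pi}\sqrt{(4-x^2)_+}$, so that $s^2+zs+1=0$. A \emph{local semicircle law} says that $m_n(z)$ is close to $s(z)$ for $v$ almost as small as the eigenvalue spacing $1/n$. \emph{Bulk universality} says that on the scale $1/n$ the eigenvalues are distributed like those of the Gaussian orthogonal ensemble (GOE).

For independent entries both statements are well understood. The local law is due to Erd\H os, Schlein and Yau \cite{ESY09}. G\"otze, Naumov and Tikhomirov \cite{GNT1} gave a self-contained proof under $4+\delta$ moments, and later under four moments \cite{GNT3}. Bulk universality was established in \cite{ESY11,TV} and subsequent works, at a fixed energy in \cite{BEYY}, and under $2+\delta$ moments in \cite{Ag}.

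The global semicircle law needs much less than independence. It holds under martingale conditions \cite{GT,GNT2} and for matrices built from linear codes \cite{CKX}. Local results for dependent entries use additional structure. They cover decaying correlations \cite{EKS} and uniformly random regular graphs \cite{BHKY,HHW,OAI}. Local laws and edge universality are also known for sample covariance matrices whose columns have strongly concentrated quadratic forms \cite{FMPW,MM,ChL}. None of these settings includes the Legendre example. In it, a new row $x$ takes at most $N$ values, so it cannot satisfy such a concentration hypothesis when $N$ is polynomial in $n$.

For random submatrices of deterministic matrices, the global spectrum was studied in \cite{CL,Fa,AF,MMP} and the norm in \cite{Tr1}. Haikin, Zamir and Gavish \cite{HZG} observed numerically that random subsets of many deterministic frames reproduce the spectral behaviour of invariant ensembles, including the size of the fluctuations. To our knowledge, neither a local law near the scale $1/n$ nor GOE statistics has been proved for such matrices. We prove both in the semicircle regime, for every matrix $A$ which satisfies a few elementary bounds.

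\subsection{Main result}
Let $J$ be the matrix of ones and let $\circ$ denote the entrywise product. We say that the conditions \Cond\ hold if, for some fixed $\eps\in(0,1/2)$, we have $N\le n^{1/\eps}$ and
\begin{align}
\|A\|&\le Nn^{-1/2-\eps},\label{c:norm}\\
\max_{a,b}|N^{-1}(A^2)_{ab}-\delta_{ab}|&\le n^{-\eps},\label{c:orth}\\
\|A\circ A-J\|&\le Nn^{-\eps},\label{c:var}\\
\max_{a,b}|A_{ab}|&\le n^{1/2-\eps}.\label{c:max}
\end{align}
The first two conditions say that $A$ has no large eigenvalue and that its rows are almost orthogonal. The last two are automatic if the off-diagonal entries are $\pm1$ and the diagonal is bounded. Since $\|A\|^2\ge(A^2)_{11}$, for large $n$ we have
\begin{equation}\label{Nn}
N\ge n^{1+2\eps}/2 .
\end{equation}

We denote by $\mathrm{Sine}_1$ the bulk limit of the GOE \cite{VV}, normalized to have intensity $1/\pi$.

\begin{theorem}\label{th:main}
Assume \Cond. For every $E\in(-2,2)$ the point process
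$$
\sum_{i=1}^n\delta_{\pi g_{sc}(E)\,n(\lambda_i-E)}
$$
converges in distribution, in the vague topology, to $\mathrm{Sine}_1$.
\end{theorem}

For $u_0\in(0,2)$ and $\delta\in(0,1)$ put
$$
\D:=\{u+iv:|u|\le u_0,\ n^{-1+\delta}\le v\le1\},\qquad \Psi=\Psi(z):=(nv)^{-1/2}+n^{-\eps}.
$$
An event holds \emph{with high probability} if its complement has probability $O(n^{-D})$ for every $D>0$.

\begin{theorem}\label{th:local}
Assume \Cond\ and fix $u_0,\delta$ and $\kappa>0$. With high probability, for all $z\in\D$,
$$
\max_{j,k\in S}|R_{jk}(z)-s(z)\delta_{jk}|\le n^\kappa\Psi(z).
$$
\end{theorem}

\begin{remark}
1. The exponent $1/2$ in \eqref{c:norm} is optimal. In the Legendre example with $n=N$ we have $\|A\|=Nn^{-1/2}$, the other conditions hold, and $W$ has three distinct eigenvalues. When $n/N$ tends to a positive constant, the global limit is of Kesten--McKay type \cite{MMP}.

2. Condition \eqref{c:orth} cannot be dropped. Duplicate every index in the Legendre example and take $n^{1+3\eps}\le N=o(n^2)$. The other conditions still hold. However, $S$ now contains a diverging number of pairs of twins, and each pair gives the eigenvalue $0$. Condition \eqref{c:var} excludes matrices which split into blocks.

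3. We do not treat the spectral edges or the regime $n\asymp N$.
\end{remark}

\subsection{Applications of the main result}
The Legendre matrix, which is the Seidel matrix of the Paley graph up to sign, satisfies $A^2=NI-J$. Symmetric conference matrices and symmetric Hadamard matrices satisfy $A^2=(N-1)I$ and $A^2=NI$, respectively. For all of them, \Cond\ holds whenever $N^\gamma\le n\le N^{1-\gamma}$ with a fixed $\gamma>0$.

Next, let $B$ be the adjacency matrix of any $d$-regular graph on $N\le n^{1/\eps}$ vertices, with $\alpha=d/N\le1/2$. Let $\lambda=\|B-\alpha J\|$. Suppose that $\alpha n\ge n^{2\eps}$, that the number of common neighbours of any two distinct vertices is within $\frac12n^{-\eps}d$ of $\alpha d$, and that
$$
\lambda/d\le\tfrac12n^{-\eps}(\alpha n)^{-1/2}.
$$
Then $A=(B-\alpha J)/\sqrt{\alpha(1-\alpha)}$ satisfies \Cond. For \eqref{c:var}, note that $A\circ A-J=(1-2\alpha)A/\sqrt{\alpha(1-\alpha)}$. So the centred adjacency matrix of a random induced subgraph on $n$ vertices has GOE statistics.

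In all these cases Theorem \ref{th:local} gives delocalization. A unit eigenvector $\y$ with eigenvalue $\lambda_i\in[-u_0,u_0]$ satisfies $|\y(j)|^2\le v\imag R_{jj}(\lambda_i+iv)$. Hence $\max_j|\y(j)|\le n^{-1/2+\delta}$ with high probability.

Finally, consider the model of \cite{GNT1}, with i.i.d.\ standardized entries having $4+\delta$ moments. For small $\eps$, truncation at the level $n^{1/2-\eps}$ changes no entry, with probability tending to one. Let $A$ be a matrix of order $N=n^3$ with such truncated entries. By the scalar and matrix Bernstein inequalities, $A$ satisfies \Cond\ with high probability. Its random principal submatrix is a truncated Wigner matrix. Thus Theorem \ref{th:main} contains the known fixed energy universality for this model.

\subsection{Sketch of the proof}
In Section \ref{sec:flow} we expose the elements of $S$ one at a time. We follow the Schur complement $K$ of the exposed block on \emph{all} the remaining indices of $A$. If the spectral parameter moves along a characteristic, each entry of $K$ is almost a martingale. Characteristics were used in a similar way for Wigner matrices in \cite{SW}. Here a step is driven by one random index, and the Ward identity alone does not control the quadratic variation. We therefore prove at the same time that the matrix $[|K_{ab}|^2]$ has a spectral gap. Such matrices are familiar from the theory of band matrices \cite{EKYY,YY}. A De Giorgi type iteration converts the gap into entrywise bounds.

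In Section \ref{sec:stein} we show that a new row has asymptotically Gaussian projections on the bulk eigenvectors of the minor. This is an application of Stein's method. The entry $A_{jt}$ is a deterministic function of $j$ and $t$, so there is no independence to use. Instead we write the factor which multiplies it as an inner product of a function of $j$ and a function of $t$, and apply \eqref{c:norm}.

In Section \ref{sec:diag} we bound all moments of $R_{jj}$ on the scale $v=1/n$. We use a version of the multiplicative descent of \cite{CMS,GNT1}. These results imply that every local limit satisfies the loop equations of the GOE. A recent theorem of Bourgade and Huang \cite{BH} then identifies the limit.

\subsection{Notations}
We put $H=n^{-1/2}A$, and write $B_{TU}$ for the submatrix of $B$ with rows in $T$ and columns in $U$. The Euclidean norm is $|\cdot|$, the operator norm is $\|\cdot\|$, and $|B|_\infty=\max_{a,b}|B_{ab}|$. Constants $c,C$ may depend on the fixed parameters, and $n$ is always large. The relation $X\lesssim Y$ means $X\le(\log n)^CY$. A Nevanlinna function is a holomorphic function on the upper half-plane $\C^+$ with nonnegative imaginary part. We extend it by $f(\bar w)=\overline{f(w)}$.

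\section{Proof of the main result}\label{sec:main}

For $T\subset[N]$ and $a,b\notin T$ put
$$
h_a=H_{Ta},\qquad R^{[T]}(z)=(H_{TT}-z)^{-1},\qquad K^{[T]}_{ab}(z)=H_{ab}-h_a^\top R^{[T]}(z)h_b .
$$
The following general bound is proved in Section \ref{sec:flow}.

\begin{theorem}\label{th:general}
Under the assumptions of Theorem \ref{th:local}, let $T$ be a uniformly random set of size $n-1$ or $n-2$. With high probability, $|K^{[T]}(z)+s(z)I|_\infty\le n^\kappa\Psi(z)$ for all $z\in\D$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:local}]
For distinct $j,k\in S$ let $T=S\setminus\{j,k\}$. The $2\times2$ block of $R$ on $\{j,k\}$ is the inverse of the same block of $K^{[T]}-z$. Since $-s-z=1/s$, it suffices to apply Theorem \ref{th:general} with a smaller $\kappa$ and to take a union bound over the pairs in $S$.
\end{proof}

We use the following characterization, which is the case $\beta=1$ of \cite[Theorem 1.5]{BH}.

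\begin{theorem}[Bourgade--Huang]\label{th:BH}
Let $f$ be a random Nevanlinna function whose representing measure is a locally finite point configuration, with multiplicities allowed. Suppose that $f(w)$ has finite moments of all orders. Suppose also that for all $p\ge0$ and $w,w_1,\dots,w_p\in\C\setminus\R$,
$$
\E\Big[(f(w)^2+1+f'(w))\prod_{k=1}^pf(w_k)\Big]+2\sum_{k=1}^p\E\Big[\partial_{w_k}\frac{f(w)-f(w_k)}{w-w_k}\prod_{l\ne k}f(w_l)\Big]=0 .
$$
Then the configuration has the law $\mathrm{Sine}_1$.
\end{theorem}

The following notation is also used in Sections \ref{sec:stein} and \ref{sec:diag}. Fix $E\in(-2,2)$. Let $j$ be a uniform element of $S$ and $T=S\setminus\{j\}$. Given $T$, the index $j$ is uniform on $[N]\setminus T$. We write $\E_j$ for this conditional expectation. Let $E+x_i/n$ and $\y_i$ be the eigenvalues and orthonormal eigenvectors of $H_{TT}$. Put $\xi_i=\sum_{t\in T}A_{jt}\y_i(t)$ and
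\begin{gather*}
f_n(w)=m_n(E+w/n),\qquad \theta_n(w)=-R_{jj}(E+w/n),\\
g_n(w)=\sum_i\frac1{x_i-w},\qquad q_n(w)=\sum_i\frac{\xi_i^2}{x_i-w}.
\end{gather*}
The Schur complement formula gives
\begin{equation}\label{schur}
\theta_n=\frac1{E+w/n-H_{jj}+q_n},\qquad f_n=g_n-\theta_n\Big(q_n'+\frac1n\Big),\qquad |f_n-g_n|\le\frac1{\imag w}.
\end{equation}
Moreover,
\begin{equation}\label{exch}
\E(\theta_n(w)\mid S)=-f_n(w).
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Step 1. The limit of a new row.} By Lemma \ref{lem:diag}, \eqref{exch} and \eqref{schur}, all moments of $\theta_n(i)$, $f_n(i)$ and $g_n(i)$ are bounded in $n$. By Lemma \ref{lem:quad}, $q_n(i)$ is tight. So Lemma \ref{lem:nev} allows us to pass to a subsequence along which $(f_n,g_n,q_n,\theta_n)$ converges in distribution, locally uniformly, to some $(f,g,q,\theta)$. The functions $f,g,\theta$ and their derivatives have all moments. The representing measures of $f$ and $g$ are point configurations.

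By the second part of Lemma \ref{lem:diag}, almost surely there is a sequence $L\to\infty$ along which $|g(iL)|\le C$ and $\imag g(iL)\ge c$. Hence $g$ has no linear term and has infinitely many poles. We again call them $x_i$. We claim that, jointly in distribution with $g$,
\begin{equation}\label{qlimit}
q(w)=g(w)+\sum_i\frac{\xi_i^2-1}{x_i-w},
\end{equation}
where the $\xi_i$ are now independent standard Gaussian variables, independent of $g$.

To see this, fix $w$ and a large $L$. By Lemma \ref{lem:quad} with $p=1$, the difference
$$
q_n(w)-g_n(w)-\sum_{|x_i|\le L}\frac{\xi_i^2-1}{x_i-w}
$$
is the sum of a term which tends to zero in probability and a term with conditional second moment at most
$$
C\sum_{|x_i|>L}|x_i-w|^{-2}+o_{\Pb}(1)\le CL^{-1}\imag g_n(iL)+o_{\Pb}(1).
$$
This is negligible as $n\to\infty$ and then $L\to\infty$. The number of $x_i$ in $[-L,L]$ is tight. By Lemma \ref{lem:stein} and the method of moments, the conditional law given $T$ of the corresponding $\xi_i$ approaches the standard Gaussian law, in probability. The argument applies to finitely many $w$ at once, and \eqref{qlimit} follows.

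In particular $\imag q>0$ on $\C^+$, and $q$ and its derivatives have all moments. Passing to the limit in \eqref{schur} and \eqref{exch}, we get
\begin{equation}\label{limits}
\theta=\frac1{E+q},\qquad f=g-\theta q',\qquad \E(\theta(w)\mid f)=-f(w).
\end{equation}

\emph{Step 2. The loop equations.} Put $F=\prod_{k=1}^pf(w_k)$, $F_k=\prod_{l\ne k}f(w_l)$ and $\Phi=\theta(w)F$. As a function of a single $\xi_i$, $\Phi$ is rational and has no real poles. Therefore $\E(\xi_i^2-1)\Phi=\E\,\xi_i\partial_i\Phi$ conditionally on $g$. Summing over $i$, we obtain
\begin{equation}\label{ibp}
\E[(q(w)-g(w))\Phi]=\E[\mathcal X\Phi],\qquad \mathcal X:=\sum_i\frac{\xi_i}{x_i-w}\,\partial_i .
\end{equation}
The summation is justified as follows. The series \eqref{qlimit} converges in $L^2$. Also $|\xi_i\partial_i\Phi|\le Y\xi_i^2(1+|x_i|)^{-1}$, where $Y$ has all moments, and $\sum_i\xi_i^2(1+x_i^2)^{-1}=\imag q(i)$.

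For every nonreal $w'$ we have $\mathcal Xq(w')=2(q(w)-q(w'))/(w-w')$. Together with \eqref{limits} this gives
$$
\mathcal X\theta(w)=2\theta'(w),\qquad \theta(w)\,\mathcal Xf(w_k)=2\partial_{w_k}\frac{\theta(w)-\theta(w_k)}{w-w_k}.
$$
Since $q\theta=1-E\theta$ and $g\theta=f\theta-\theta'$, equation \eqref{ibp} becomes
$$
\E\big[\big(1-(E+f(w))\theta(w)-\theta'(w)\big)F\big]=2\sum_k\E\Big[F_k\,\partial_{w_k}\frac{\theta(w)-\theta(w_k)}{w-w_k}\Big].
$$
Apart from the constant term, this identity is linear in $\theta$, with coefficients which are functions of $f$. By \eqref{limits} we may replace $\theta$ by $-f$:
$$
\E\big[(f(w)^2+Ef(w)+1+f'(w))F\big]+2\sum_k\E\Big[F_k\,\partial_{w_k}\frac{f(w)-f(w_k)}{w-w_k}\Big]=0 .
$$
Let $\rho=\pi g_{sc}(E)=\sqrt{1-E^2/4}$. By linearity, $\rho^{-1}(f(w/\rho)+E/2)$ satisfies the assumptions of Theorem \ref{th:BH}. Its poles are those of $f$ multiplied by $\rho$. By Lemma \ref{lem:nev}, the point process in Theorem \ref{th:main} thus converges to $\mathrm{Sine}_1$ along our subsequence. Every subsequence contains a further subsequence of this kind, which proves the theorem.
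\end{proof}

\section{Proof of the general bound of Theorem \ref{th:general}}\label{sec:flow}

All the functions involved are Lipschitz on $\D$ with constant $n^C$. So it is enough to treat one $z\in\D$, with uniform estimates. Write $s=s(z)$. We may assume that $4\kappa<\min(\delta,\eps)$. Put $\Lambda=n^\kappa\Psi$, so that $\Lambda\le n^{-c}$ and $\Lambda^2\le\Psi$.

Expose the elements of $S$ in a uniformly random order. Let $S_k$ consist of the first $k$ of them and let $U_k=[N]\setminus S_k$. For $0\le k\le n$ define
$$
z_k=z+\frac{n-k}ns=-\frac1s-\frac kns,\qquad L_k=nv+n-k,\qquad K_k=K^{[S_k]}(z_k).
$$
Put $s^-=|s|^2$, $s^+=s^2$ and $t_k^\pm=(n-ks^\pm)^{-1}$. Since $\imag s\ge c$ and $|s|\le1$ on $\D$,
\begin{equation}\label{sizes}
\imag z_k=\Big(\frac1{|s|^2}-\frac kn\Big)\imag s\asymp\frac{L_k}n,\qquad t_k^-\asymp\frac1{L_k},\qquad |t_k^+|\le\frac Cn .
\end{equation}
We often use the bounds $\sum_lL_l^{-1}\le C\log n$ and $\sum_{l<k}L_l^{-1-\gamma}\le CL_k^{-\gamma}$ for fixed $\gamma>0$.

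Functions and matrices indexed by $U_k$ are extended by zero. We use the normalized norms
$$
\|\phi\|_r=\Big(\frac1N\sum_a|\phi(a)|^r\Big)^{1/r},\qquad \nm{B}=\frac{\|B\|}N,\qquad \row{B}=\max_a\|B_{a\cdot}\|_2 .
$$
The operator norm of a symmetric matrix is at most its largest absolute row sum. Hence, for complex symmetric $B$ and $B'$,
\begin{equation}\label{schurtest}
\nm{B\circ B'}\le\row{B}\row{B'}.
\end{equation}

Let $Q_k^-$ and $Q_k^+$ be the off-diagonal parts of $K_k\circ\overline{K_k}$ and $K_k\circ K_k$. Let $d_k(a)=K_k(a,a)+ks/n$. Define the stopping time $\tau$ as the first $k\le n$ at which either the conclusion of Lemma \ref{lem:rip} or one of the inequalities
\begin{align}
\big|K_k+\tfrac knsI\big|_\infty&\le\Lambda,\label{H1}\\
\nm{Q_k^\pm-t_k^\pm J}&\le\Lambda^{1/2}/L_k\label{H2}
\end{align}
fails. Here $I$ and $J$ are indexed by $U_k$. If there is no such $k$, put $\tau=\infty$. We will prove that, with high probability, \eqref{H1} and \eqref{H2} hold for all $k\le\min(\tau,n)$. Together with Lemma \ref{lem:rip}, this shows that $\tau=\infty$ with high probability.

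\subsection{One step}
Let $k<\min(\tau,n)$, and let $\E_e$ denote the average over $e\in U_k$. We first change the spectral parameter. Put $G=R^{[S_k]}(z_k)$, $\widetilde G=R^{[S_k]}(z_{k+1})$ and $\widetilde K=K^{[S_k]}(z_{k+1})$. Then
$$
\widetilde K=K_k+\Sigma,\qquad \Sigma_{ab}=\frac sn\,h_a^\top G\widetilde Gh_b .
$$
Let $O$ be the off-diagonal part of $\widetilde K$. If the next exposed index is $e$, one step of Gaussian elimination gives, on $U_{k+1}\times U_{k+1}$,
\begin{equation}\label{step}
K_{k+1}=\widetilde K-\Pi^e,\qquad \Pi^e_{ab}:=\omega_eO_{ae}O_{eb},\qquad \omega_e:=(\widetilde K_{ee}-z_{k+1})^{-1}.
\end{equation}
The matrices $\Pi^e$ and $D:=\Sigma-\E_e\Pi^e$ are defined on all of $U_k\times U_k$. We add a subscript $k$ to these objects when needed.

\begin{lemma}\label{lem:step}
For $k<\min(\tau,n)$ and $a,b\in U_k$ we have
\begin{gather}
|\Sigma|_\infty\le CL_k^{-1},\quad \row{\Sigma}\le CL_k^{-3/2},\quad |O|_\infty\le2\Lambda,\quad \nm{O}\le CL_k^{-1},\label{basic}\\
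\big|\E_e|O_{ae}|^2-t_k^-\big|\le C\Lambda/L_k,\qquad |\omega_a-s+s^2d_k(a)|\le C\Psi,\label{ward}\\
\Big|D_{ab}+\frac sn\delta_{ab}-s^2\,\E_e\,d_k(e)O_{ae}O_{eb}\Big|\lesssim\Psi/L_k .\label{drift}
\end{gather}
The off-diagonal part $D^\circ$ of $D$ satisfies $\row{D^\circ}\le C\Lambda L_k^{-3/2}$.
\end{lemma}

\begin{proof}
Write $U=U_k$, $L=L_k$ and $\eta=L/n$. Let $\Gamma=\Gamma_k$ be the matrix from Lemma \ref{lem:rip}. That lemma gives $\|H_{S_kU}\|^2\le2N/n$. Hence $Y:=\widetilde GH_{S_kU}$ satisfies $\|Y\|\le C\eta^{-1}\sqrt{N/n}$. The Ward identity $|Gh_a|^2=-\imag K_k(a,a)/\imag z_k$ and \eqref{H1} give $|Gh_a|^2\le C/\eta$. Since $\widetilde G=G-\frac snG\widetilde G$ and $\|\widetilde G\|\le C/\eta$, the same bound holds for $\widetilde Gh_a$. This proves the first three bounds in \eqref{basic}. The fourth follows from
$$
\|\widetilde K\|\le\|H\|+\|H_{S_kU}\|\,\|Y\|\le CN/L
$$
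and the boundedness of the diagonal of $\widetilde K$. Next, $\omega_a^{-1}=1/s+d_k(a)+O(1/L)$. As $\Lambda^2+1/L\le C\Psi$, this gives the second bound in \eqref{ward}.

Let $v_a\in\C^N$ be equal to $1$ at $a$, to $-\widetilde Gh_a$ on $S_k$, and to $0$ elsewhere. Then $\widetilde K_{ae}=(Hv_a)_e$ for all $e\in U$. Consequently
\begin{equation}\label{vv}
\E_e\widetilde K_{ae}\widetilde K_{eb}=\frac1nv_a^\top(I+\Gamma)v_b,\qquad \E_e|\widetilde K_{ae}|^2=\frac1nv_a^*(I+\Gamma)v_a .
\end{equation}
By the Ward identity, \eqref{H1} and \eqref{sizes},
$$
\frac{|v_a|^2}n=\frac1n\Big(1-\frac{\imag\widetilde K_{aa}}{\imag z_{k+1}}\Big)=t_k^-+O(\Lambda/L).
$$
Lemma \ref{lem:rip} gives $n^{-1}|v_a^\top\Gamma v_b|\lesssim n^{-\eps}/L$, and the same bound for $n^{-1}v_a^*\Gamma v_a$. The terms with $e\in\{a,b\}$ contribute $O(1/N)=O(n^{-\eps}/L)$ to \eqref{vv}. The first bound in \eqref{ward} follows.

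Since $v_a^\top v_b=\delta_{ab}+h_a^\top\widetilde G^2h_b$, we may write
\begin{align*}
D_{ab}+\frac sn\delta_{ab}={}&-\E_e(\omega_e-s)O_{ae}O_{eb}-\frac snv_a^\top\Gamma v_b\\
&+\frac snh_a^\top(G-\widetilde G)\widetilde Gh_b+\frac s{|U|}\sum_{e\in\{a,b\}}\widetilde K_{ae}\widetilde K_{eb}.
\end{align*}
The third term is $O(L^{-2})$, and $\E_e|O_{ae}O_{eb}|\le C/L$. This proves \eqref{drift}.

It remains to bound the row norms of the four terms. For the first we get $C\Lambda\row{O}\nm{O}\le C\Lambda L^{-3/2}$. For the third we get $CL^{-5/2}$, and for the off-diagonal part of the fourth $CN^{-1}L^{-1/2}$. For the second term, observe that $(v_a^\top\Gamma v_b)_{b\in U}=(\Gamma v_a)_U-Y^\top(\Gamma v_a)_{S_k}$. Lemma \ref{lem:rip} gives $|(\Gamma v_a)_{S_k}|\lesssim n^{-\eps}|v_a|$. By \eqref{c:norm}, \eqref{Nn} and \eqref{vv},
$$
|\Gamma v_a|\le|v_a|+\frac n{|U|}\|H\|\,|(Hv_a)_U|\le Cn^{-\eps}\sqrt{N/n}\,|v_a|.
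$$
So the second term has row norm $\lesssim n^{-\eps}L^{-3/2}$. All four bounds are at most $C\Lambda L^{-3/2}$.
\end{proof}

Put $\widetilde Q^-=O\circ\bar O$, $\widetilde Q^+=O\circ O$ and $B^\pm=\widetilde Q^\pm-t_k^\pm J$. By \eqref{schurtest} and Lemma \ref{lem:step}, for $k<\min(\tau,n)$,
\begin{equation}\label{Qtilde}
\nm{\widetilde Q^\pm}\le C/L_k,\qquad \nm{B^\pm}\le\nm{Q_k^\pm-t_k^\pm J}+C/L_k^2\le2\Lambda^{1/2}/L_k .
\end{equation}

\subsection{The spectral gap}
We prove \eqref{H2} for $k\le\min(\tau,n)$. Since $K_k=\widetilde K-\Sigma$ and $K_{k+1}=\widetilde K-\Pi^e$, the off-diagonal entries of $Q_{k+1}^--Q_k^-$ on $U_{k+1}$ agree with those of
$$
Z^-:=2\re\big(\bar O\circ(\Sigma-\Pi^e)\big)+\Pi^e\circ\overline{\Pi^e}-\Sigma\circ\bar\Sigma .
$$
The same holds for $Q^+$ with $Z^+:=2\,O\circ(\Sigma-\Pi^e)+\Pi^e\circ\Pi^e-\Sigma\circ\Sigma$.

\emph{The conditional mean.} By \eqref{schurtest} and Lemma \ref{lem:step},
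$$
\nm{\bar O\circ D}+\nm{O\circ D}+\nm{\Sigma\circ\bar\Sigma}+\nm{\Sigma\circ\Sigma}\le C\Lambda/L_k^2 .
$$
In the term which is quadratic in $\Pi^e$, we replace $\omega_e$ by $s$ and use \eqref{Qtilde}. Up to an error of norm $C\Lambda/L_k^2$, the mean of this term is
$$
\frac{s^\pm}{|U_k|}(\widetilde Q^\pm)^2,\quad\text{and hence also}\quad s^\pm(t_k^\pm)^2J+\frac{s^\pm t_k^\pm}{|U_k|}(JB^\pm+B^\pm J).
$$
We have $s^\pm(t_k^\pm)^2=t_{k+1}^\pm-t_k^\pm+O(L_k^{-3})$. By \eqref{ward}, all entries of $B^-J/|U_k|$ are $O(\Lambda/L_k)$. For the sign $+$ we use $|t_k^+|\le C/n$ instead. With $b_k^\pm:=\nm{Q_k^\pm-t_k^\pm J}$, in both cases
\begin{equation}\label{meanZ}
\nm{\E_eZ^\pm-(t_{k+1}^\pm-t_k^\pm)J}\le C\Lambda/L_k^2+Cb_k^\pm/n .
\end{equation}

\emph{The fluctuations.} Let $\Omega_e$ be the diagonal matrix with entries $O_{ae}$, $a\in U_k$. Then
$$
X:=N^{-1}\,\bar O\circ\Pi^e=N^{-1}\omega_e\,\Omega_e\bar O\,\Omega_e .
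$$
Hence $\|X\|\le C\Lambda^2/L_k$ and
$$
\|\E_eXX^*\|\le C\Lambda^2\nm{O}^2\,\|\E_e\Omega_e\Omega_e^*\|\le C\Lambda^2/L_k^3 .
$$
The same bounds hold with $O$ in place of $\bar O$. The quadratic term $X':=N^{-1}\Pi^e\circ\overline{\Pi^e}$ is a bounded multiple of $N^{-1}\phi_e\phi_e^\top$, where $\phi_e$ is the $e$-th column of $\widetilde Q^-$. Since $\|\phi_e\|_2^2\le C\Lambda^2/L_k$, we get $\|X'\|\le C\Lambda^2/L_k$ and
$$
\|\E_eX'X'^*\|\le C\Lambda^2L_k^{-1}\nm{\widetilde Q^-}^2\le C\Lambda^2/L_k^3 .
$$
The term $N^{-1}\Pi^e\circ\Pi^e$ is treated in the same way. All these matrices are symmetric, so $X^*X$ obeys the same bounds as $XX^*$. By Theorem \ref{th:freedman} and a union bound over $k$, with high probability,
\begin{equation}\label{noiseZ}
\Big\|\sum_{l<\min(k,\tau)}(Z_l^\pm-\E_eZ_l^\pm)\Big\|_*\lesssim\Lambda/L_k\quad\text{for all }k\le n .
\end{equation}

Restriction to $U_k$ does not increase the operator norm, and removal of the diagonal at most doubles it. The diagonal of $t_k^\pm J$ contributes at most $C/(NL_k)$ to $b_k^\pm$. By \eqref{c:var}, $b_0^\pm\le Cn^{-1-\eps}$. Summing \eqref{meanZ} and using \eqref{noiseZ}, we find for $k\le\min(\tau,n)$
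$$
b_k^\pm\le(\log n)^C\frac\Lambda{L_k}+\frac Cn\sum_{l<k}b_l^\pm .
$$
Gronwall's inequality gives $b_k^\pm\lesssim\Lambda/L_k$, and \eqref{H2} follows.

\subsection{From averages to maxima}
The next lemma is deterministic. In it, and in the rest of this section, $\E_e$ inside a sum over $l$ is the average over $e\in U_l$.

\begin{lemma}\label{lem:DG}
Let $k_0\le\min(\tau,n)$ and $\sigma\ge1/n$. Suppose that the functions $\phi_k:U_k\to[0,n]$, $k\le k_0$, satisfy $\|\phi_k\|_1\le\sigma$ and
$$
\phi_k(a)\le\sigma+\log^3n\sum_{l<k}\E_e\,\widetilde Q_l^-(a,e)\phi_l(e),\qquad a\in U_k .
$$
Then $\phi_k(a)\lesssim\sigma$ for all $k\le k_0$ and $a\in U_k$.
\end{lemma}

\begin{proof}
Let $y\ge\sigma$ and $\psi_l=(\phi_l-y)_+$. Since $\phi_l\le y+\psi_l$ and $\|\psi_l\|_1\le y$, the decomposition $\widetilde Q_l^-=t_l^-J+B_l^-$ and \eqref{ward} give
$$
\E_e\,\widetilde Q_l^-(a,e)\phi_l(e)\le Cy/L_l+|\E_e\,B_l^-(a,e)\psi_l(e)| .
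$$
We sum over $l$ and use \eqref{Qtilde} to obtain
$$
\max_{k\le k_0}\|(\phi_k-y\log^5n)_+\|_2\le\Lambda^{1/2}\log^5n\,\max_{k\le k_0}\|(\phi_k-y)_+\|_2 .
$$
Start with $y=\sigma$ and iterate. Recall that $\Lambda\le n^{-c}$ and $N\le n^{1/\eps}$. After a bounded number $m$ of steps we have $\|(\phi_k-\sigma\log^{5m}n)_+\|_2\le\sigma N^{-1/2}$. Finally, $\max_a|\psi(a)|\le N^{1/2}\|\psi\|_2$ for every function $\psi$.
\end{proof}

\subsection{The entries}
We now prove \eqref{H1}. Let $M_k$ be the sum of the martingale differences $\E_e\Pi_l^e-\Pi_l^{e}$, evaluated at the exposed indices, over $l<\min(k,\tau)$. By \eqref{step}, for $k\le\min(\tau,n)$ and $a,b\in U_k$,
\begin{equation}\label{duhamel}
K_k(a,b)=H_{ab}+M_k(a,b)+\sum_{l<k}D_l(a,b).
\end{equation}
The increments of $M_k(a,b)$ are $O(\Lambda^2)=O(\Psi)$. Its predictable quadratic variation is at most a constant times
$$
V_k(a,b):=\sum_{l<\min(k,\tau)}\E_e\,\widetilde Q_l^-(a,e)\widetilde Q_l^-(e,b)\le1 .
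$$
Apply Theorem \ref{th:freedman} in dimension one, with a union bound over $a,b,k$ and over dyadic values of the variation. With high probability,
\begin{equation}\label{MV}
|M_k(a,b)|^2\le CV_k(a,b)\log^2n+C\Psi^2\log^4n\quad\text{for all }a,b,k .
\end{equation}

\emph{The quadratic variation.} Fix $k_0\le\min(\tau,n)$ and $b\in U_{k_0}$. Let $l<k_0$ and $e\in U_l\setminus\{b\}$. By \eqref{duhamel}, \eqref{MV} and \eqref{c:max},
$$
\widetilde Q_l^-(e,b)\le C\Psi^2\log^4n+CV_l(e,b)\log^2n+Cr_l(e)^2,
$$
where $r_l(e)=|\Sigma_l(e,b)+\sum_{m<l}D_m^\circ(e,b)|$. Lemma \ref{lem:step} gives $\|r_l\|_2\le C\Lambda L_l^{-1/2}$. Therefore
$$
\E_e\,\widetilde Q_l^-(a,e)r_l(e)^2\le C\Lambda^2\|r_l\|_2^2\le C\Lambda^4/L_l\le C\Psi^2/L_l .
$$
Substituting in the definition of $V_k$, we get for $k\le k_0$
$$
V_k(a,b)\le\Psi^2\log^6n+\log^3n\sum_{l<k}\E_e\,\widetilde Q_l^-(a,e)V_l(e,b).
$$
Moreover $\|V_k(\cdot,b)\|_1\le C\sum_{l<k}L_l^{-2}\le C\Psi^2$ by \eqref{ward}. Lemma \ref{lem:DG} yields $V_k(a,b)\lesssim\Psi^2$. By \eqref{MV}, $|M_k(a,b)|\lesssim\Psi$ for all $k\le\min(\tau,n)$ and $a,b\in U_k$.

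\emph{The diagonal.} Now \eqref{duhamel} and \eqref{drift} give
\begin{equation}\label{deq}
\Big|d_k(a)-s^2\sum_{l<k}\E_e\,\widetilde Q_l^+(a,e)d_l(e)\Big|\lesssim\Psi .
\end{equation}
By \eqref{Qtilde} and \eqref{sizes},
$$
\sum_l\nm{\widetilde Q_l^+}\le\sum_l\big(C/n+2\Lambda^{1/2}/L_l\big)\le C .
$$
So Gronwall's inequality gives $\|d_k\|_2\lesssim\Psi$. Since $|\widetilde Q^+(a,e)|=\widetilde Q^-(a,e)$, inequality \eqref{deq} allows us to apply Lemma \ref{lem:DG} to $\phi_k=|d_k|$. Hence $|d_k(a)|\lesssim\Psi$ for all $a\in U_k$.

\emph{Conclusion.} Inserting the last bound in \eqref{drift} and \eqref{duhamel}, we obtain
\begin{equation}\label{final}
\big|K_k+\tfrac knsI\big|_\infty\lesssim\Psi,\qquad k\le\min(\tau,n).
\end{equation}
This implies \eqref{H1}, so $\tau=\infty$ with high probability. Let $k\in\{n-2,n-1\}$. Then $|z_k-z|\le2/n$. As in the estimate of $\Sigma$, we get $|K^{[S_k]}(z)-K_k|_\infty\le C/(nv)$. Thus \eqref{final} proves Theorem \ref{th:general}. \qed

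\section{Projections of a new row on the eigenvectors}\label{sec:stein}

We return to the notation of Section \ref{sec:main}. Let $M=n^\delta$, and let $\mathcal V_T$ be the span of the $\y_i$ with $|x_i|\le M$. For $\y\in\mathcal V_T$ put $\xi_\y=\sum_{t\in T}A_{jt}\y(t)$. Let $\gamma_r$ be the $r$-th moment of the standard Gaussian law, and set
$$
\Delta_r:=\sup\{|\E_j\xi_\y^r-\gamma_r|:\y\in\mathcal V_T,\ |\y|=1\}.
$$
If $\mathcal V_T=\{0\}$, put $\Delta_r=0$.

\begin{lemma}\label{lem:stein}
For every $r\ge1$ and $\delta\in(0,1)$ we have $\E\Delta_r\le Cn^{-\eps}M^r$.
\end{lemma}

\begin{proof}
Let the unit vector $\y\in\mathcal V_T$ and the number $\chi\in[-1,1]$ be arbitrary functions of $T$. If $\mathcal V_T=\{0\}$, take $\y=0$ and $\chi=0$. Write $\xi=\xi_\y$. It suffices to prove that
\begin{equation}\label{steinid}
|\E\chi(\xi^r-(r-1)\xi^{r-2})|\le Cn^{-\eps}M^r ,
\end{equation}
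where the second term is absent for $r=1$. Indeed, we may choose $\y$ and $\chi$ so as to maximize the conditional expectation given $T$, and then use induction on $r$.

Let $t$ be a uniform element of $T$ and $T'=T\setminus\{t\}$. Given $T'$, the pair $(j,t)$ is a uniform pair of distinct indices outside $T'$. The quantities $\chi$ and $\y$ depend on $t$ but not on $j$. Let $\y'$ be the restriction of $\y$ to $T'$, and let $h_a=H_{T'a}$. Put $\psi=\sqrt n\,\y(t)$ and $\xi_0=\sqrt n\,h_j^\top\y'$. Then $\xi=\xi_0+H_{jt}\psi$, and
\begin{equation}\label{expand}
\begin{split}
\E\chi\xi^r&=(n-1)\,\E\,\chi\,\y(t)A_{jt}\xi^{r-1}\\
&=\frac{n-1}n\sum_{l=0}^{r-1}\binom{r-1}ln^{(1-l)/2}\,\E\,A_{jt}^{l+1}\chi\psi^{l+1}\xi_0^{r-1-l}.
\end{split}
\end{equation}
All variables here are bounded by a power of $n$. We may therefore condition on a set $T'$ for which the conclusions of Theorem \ref{th:general} and Lemma \ref{lem:rip} hold.

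We first factorize $\xi_0$. Let $v=M/n$, $z=E+iv$ and $P=[(H_{T'T'}-E)^2+v^2]^{-1/4}$. For real $\lambda$,
$$
\frac1{|\lambda-z|}\le1+C\sum_{m\ge0:\,2^mv\le1}\imag\frac1{\lambda-E-i2^mv}.
$$
Hence $|Ph_a|^2\le|h_a|^2+C\log n\lesssim1$ for all $a\notin T'$. Also $R^{[T]}_{tt}(z)=(K^{[T']}_{tt}(z)-z)^{-1}$ is bounded, so
$$
\psi^2\le2nv\imag R^{[T]}_{tt}(z)\le CM .
$$
The vector $\zeta=(H_{TT}-z)\y$ satisfies $|\zeta|\le2v$. Let $\zeta'$ be its restriction to $T'$. Then $\y'=R^{[T']}(z)(\zeta'-\y(t)h_t)$, and so
$$
|P^{-1}\y'|=|P(\zeta'-\y(t)h_t)|\le2\sqrt v+|\y(t)|\,|Ph_t|\lesssim\sqrt v .
$$
We conclude that
$$
\xi_0=\langle\alpha_j,\beta_t\rangle,\qquad \alpha_j:=Ph_j,\quad \beta_t:=\sqrt n\,P^{-1}\y',\qquad |\alpha_j|\lesssim1,\quad |\beta_t|\lesssim M^{1/2}.
$$
Taking tensor powers, we obtain $\chi\psi^{l+1}\xi_0^{r-1-l}=\langle\hat\alpha_j,\hat\beta_t\rangle$ with $|\hat\alpha_j|\lesssim1$ and $|\hat\beta_t|\lesssim M^{r/2}$.

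For any $N\times N$ matrix $B$, the Cauchy--Schwarz inequality gives
$$
\Big|\sum_{j,t}B_{jt}\langle\hat\alpha_j,\hat\beta_t\rangle\Big|\le\|B\|\Big(\sum_j|\hat\alpha_j|^2\Big)^{1/2}\Big(\sum_t|\hat\beta_t|^2\Big)^{1/2}.
$$
Applying this to the off-diagonal part of $B$, restricted to the complement of $T'$, we get
\begin{equation}\label{bilinear}
\big|\E\big(B_{jt}\,\chi\psi^{l+1}\xi_0^{r-1-l}\mid T'\big)\big|\lesssim N^{-1}\|B\|\,M^{r/2}.
\end{equation}

By \eqref{bilinear} with $B=A$ and by \eqref{c:norm}, the term $l=0$ in \eqref{expand} is $\lesssim n^{-\eps}M^{r/2}$. The terms with $l\ge2$ satisfy the same bound, because \eqref{c:max} and \eqref{c:orth} give $n^{(1-l)/2}\E|A_{jt}|^{l+1}\le Cn^{-\eps}$. In the term $l=1$ we replace $A_{jt}^2$ by $1$, using \eqref{bilinear} with $B=A\circ A-J$ and \eqref{c:var}. Then we replace $\xi_0$ by $\xi$, using $|H_{jt}|\le n^{-\eps}$. Both errors are $\lesssim n^{-\eps}M^{r/2}$. What remains is
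$$
(r-1)\frac{n-1}n\,\E\chi\psi^2\xi^{r-2}=(r-1)\,\E\chi|\y|^2\xi^{r-2}=(r-1)\,\E\chi\xi^{r-2}.
$$
This proves \eqref{steinid}.
\end{proof}

Put $M_1=M^{1/2}$ and $c_i(w)=(x_i-w)^{-1}-(x_i-iM_1)^{-1}$.

\begin{lemma}\label{lem:quad}
Let $p\ge1$ be an integer, and let $\delta$ be small enough in terms of $p$ and $\eps$.

$(i)$ With high probability, uniformly in $w\in\C^+$ with $|w|\le M_1$,
$$
q_n(w)-g_n(w)=\sum_{|x_i|\le M}c_i(w)(\xi_i^2-1)+O(n^{-c}),\qquad \sum_i|x_i-iM_1|^{-2}\le\frac C{M_1}.
$$

$(ii)$ There is a function $\Delta\ge0$ of $T$ with $\E\Delta\le n^{-\eps/2}$ such that, for all complex $b_i$ which depend only on $T$ and satisfy $|b_i|\le2$,
$$
\E_j\Big|\sum_{|x_i|\le M}b_i(\xi_i^2-1)\Big|^{2p}\le C\Big(\sum_i|b_i|^2\Big)^p+\Delta .
$$
\end{lemma}

\begin{proof}
By Theorems \ref{th:local} and \ref{th:general} and by \eqref{schur}, with high probability $q_n(iL)$ and $g_n(iL)$ both equal $s(E+iL/n)+O(n^{-c})$ for $L\in\{M_1,M\}$. This gives the second bound in $(i)$, and
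$$
q_n(w)-g_n(w)=\sum_ic_i(w)(\xi_i^2-1)+O(n^{-c}).
$$
For $|x_i|>M$ we have $|c_i(w)|\le CM_1M^{-1}\imag(x_i-iM)^{-1}$. So these indices contribute at most $CM_1M^{-1}\imag(q_n+g_n)(iM)=O(n^{-c})$, which proves $(i)$.

By polarization, the mixed moments of order $r$ of the $\xi_i$ with $|x_i|\le M$ differ from those of independent standard Gaussians by at most $C\Delta_r$. For Gaussian variables, $(ii)$ holds with $\Delta=0$. So we may take $\Delta=C(\dim\mathcal V_T)^{2p}\sum_{r\le4p}\Delta_r$. With high probability $\dim\mathcal V_T\le2M\imag g_n(iM)\le CM$, and $\Delta\le n^C$ always. Lemma \ref{lem:stein} gives $\E\Delta\le Cn^{-\eps}M^{6p}$.
\end{proof}

\section{Bounds for moments of diagonal entries of the resolvent}\label{sec:diag}

\begin{lemma}\label{lem:diag}
For every integer $p\ge1$ we have $\sup_n\E|R_{jj}(E+i/n)|^p<\infty$. Moreover, there are $c,C>0$ such that for every $L\ge1$,
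$$
\limsup_{n\to\infty}\Pb\big(|f_n(iL)|>C\text{ or }\imag f_n(iL)<c\big)\le C/L .
$$
\end{lemma}

\begin{proof}
Let $s_0=s(E+i0)$, so that $|s_0|=1$ and $\imag s_0>0$. Let $\gamma>0$ be a small constant depending on $E$. Choose $\delta$ as in Lemma \ref{lem:quad} for the exponent $p+1$, and so that $M_1^p\le n^{\eps/2}$. A \emph{scale} is a number $L=2^{-m}M_1\ge1$ with $m\ge0$ an integer. We abbreviate $R_{aa}(E+iL/n)$ to $R_{aa}[L]$.

For $a\in S$ let $g^a$ and $q^a$ be the functions $g_n$ and $q_n$ for $j=a$. Call $a$ \emph{bad at scale $L$} if
$$
|g^a(iL)|\le4\quad\text{and}\quad|q^a(iL)-g^a(iL)|>\gamma .
$$
If $|g_n(iL)|\le4$, then $\sum_i|c_i(iL)|^2\le C/L$ on the event of Lemma \ref{lem:quad}$(i)$. By that lemma and Markov's inequality,
$$
\Pb(j\text{ is bad at scale }L)\le CL^{-p-1}+Cn^{-\eps/2}.
$$
Let $L_a$ be the largest scale at which $a$ is bad, or $1/2$ if there is none. Put $L_*=\gamma^{-1}(1+n^{-1}\sum_{a\in S}L_a)$. Summing over the scales and using Jensen's inequality, we get
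\begin{equation}\label{Lmoments}
\E L_j^p+\E L_*^p\le C .
\end{equation}

By Theorems \ref{th:local} and \ref{th:general}, with high probability no index is bad at the scale $M_1$, and $R_{aa}[M_1]=s_0+o(1)$ for all $a$. On this event we prove by descent that, for every scale $L\ge L_*$,
\begin{equation}\label{descent}
|f_n(iL)-s_0|\le\tfrac12\imag s_0,\qquad |R_{aa}[L]|\le8/\imag s_0\quad\text{whenever }L_a<L .
\end{equation}
This is true for $L=M_1$. Suppose that it holds at all scales larger than $L$. By Lemma \ref{lem:nev}, $|f_n(iL)|\le3$ and $\imag f_n(iL)\ge\frac14\imag s_0$. By \eqref{schur}, $|g^a(iL)|\le4$ for all $a$.

If $L_a<L$, then $|q^a(iL)-f_n(iL)|\le\gamma+1/L\le2\gamma$. So \eqref{schur} gives the second bound in \eqref{descent}, as well as
$$
R_{aa}[L]=-(E+f_n(iL))^{-1}+O(\gamma).
$$
If $L_a\ge L$, then Lemma \ref{lem:nev} and \eqref{descent} at the scale $2L_a$ give $|R_{aa}[L]|\le CL_a/L$. These indices contribute at most $C(nL)^{-1}\sum_aL_a\le C\gamma$ to the average $f_n(iL)=n^{-1}\sum_aR_{aa}[L]$. Consequently
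$$
(f_n(iL)-s_0)(f_n(iL)-\bar s_0)=f_n(iL)^2+Ef_n(iL)+1=O(\gamma),
$$
with a constant depending only on $E$. Since $|f_n(iL)-\bar s_0|\ge\imag s_0$, the first bound in \eqref{descent} follows if $\gamma$ is small.

Let $L$ be the smallest scale with $L\ge L_*$ and $L>L_j$, or $L=M_1$ if there is no such scale. On the above event, Lemma \ref{lem:nev} gives
$$
|R_{jj}[1]|\le L\,|R_{jj}[L]|\le C(L_*+L_j).
$$
On its complement we use $|R_{jj}[1]|\le n$. The first statement now follows from \eqref{Lmoments}. The second follows from $\Pb(L_*>L)\le C/L$, from \eqref{descent} at the scale in $[L,2L)$, and from Lemma \ref{lem:nev}.
\end{proof}

\appendix

\section{Inequalities for martingales and random submatrices}

The first result is Tropp's matrix version of Freedman's inequality \cite{Tr2}.

\begin{theorem}\label{th:freedman}
Let $X_1,\dots,X_n$ be martingale differences with values in the complex $d\times d$ matrices, with $\|X_k\|\le b$. Let $V$ be the larger of the norms of $\sum_k\E_{k-1}X_kX_k^*$ and $\sum_k\E_{k-1}X_k^*X_k$. Then for $t,\sigma>0$,
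$$
\Pb\Big(\Big\|\sum_kX_k\Big\|\ge t,\ V\le\sigma^2\Big)\le2d\exp\Big(-\frac{t^2/2}{\sigma^2+bt/3}\Big).
$$
\end{theorem}

We apply it with $t=\sigma\log n+b\log^2n$. The second result follows from the main theorem of \cite{Tr1}.

\begin{theorem}\label{th:tropp}
Let $B$ be a real symmetric $N\times N$ matrix. Let the set $T$ contain each index independently with probability $\varrho$. Then for $p\ge\max(2,2\log N)$,
$$
(\E\|B_{TT}\|^p)^{1/p}\le C\big(p|B|_\infty+\sqrt{p\varrho}\,\max_a|B_{a\cdot}|+\varrho\|B\|\big).
$$
\end{theorem}

\begin{lemma}\label{lem:rip}
Assume \Cond. Let $S_k$ be a uniformly random set of size $k\le n$, let $U_k=[N]\setminus S_k$, and put
$$
\Gamma_k:=\frac n{N-k}H_{[N]U_k}H_{U_k[N]}-I .
$$
With high probability, every set $T=S_k\cup\{a,b\}$ with $a,b\in U_k$ satisfies
$$
\|H_{TT}\|\le\log^3n,\qquad \|(\Gamma_k)_{TT}\|\le n^{-\eps}\log^3n .
$$
\end{lemma}

\begin{proof}
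With high probability, $S_k$ can be coupled to lie inside a random set as in Theorem \ref{th:tropp}, with $\varrho=2n/N$. For a symmetric matrix $B$ put
$$
\nu(B)=|B|_\infty+\sqrt\varrho\,\max_a|B_{a\cdot}|+\varrho\|B\| .
$$
Theorem \ref{th:tropp} with $p=\log^2n$ gives $\|B_{S_kS_k}\|\le C\nu(B)\log^2n$ with high probability. Bernstein's inequality and a union bound give $|B_{S_ka}|\le C\nu(B)\log n$ for all $a$. Hence $\|B_{TT}\|\le C\nu(B)\log^2n$ for all $T$ as in the lemma.

By \Cond, $\nu(H)\le C$. For $B=N^{-1}A^2-I$ we have $|B|_\infty\le n^{-\eps}$ and
$$
|B_{a\cdot}|\le1+N^{-1}\|A\|\sqrt{2N},\qquad \|B\|\le1+N^{-1}\|A\|^2 .
$$
So $\nu(B)\le Cn^{-\eps}$ by \eqref{c:norm} and \eqref{Nn}. Finally,
$$
(I+\Gamma_k)_{TT}=\frac N{N-k}\Big(I+B_{TT}-\frac nNH_{TS_k}H_{S_kT}\Big),
$$
and $n/N\le2n^{-2\eps}$.
\end{proof}

\section{An auxiliary lemma}

\begin{lemma}\label{lem:nev}
Let $f$ be a Nevanlinna function.

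$(i)$ If $0<L\le L'$, then $|f(iL)|\le(L'/L)|f(iL')|$ and $\imag f(iL)\ge(L/L')\imag f(iL')$.

$(ii)$ For $w$ in a compact subset of $\C^+$ and $k\ge0$, we have $|f^{(k)}(w)|\le C|f(i)|$. The Nevanlinna functions with $|f(i)|\le1$ form a compact set for locally uniform convergence.

$(iii)$ Locally uniform convergence of Nevanlinna functions implies vague convergence of their representing measures.
\end{lemma}

\begin{proof}
The integral representation of $f$ gives $|f'(w)|\le\imag f(w)/\imag w$. Hence $\log|f|$ and $\log\imag f$ have gradients bounded by $1/\imag w$, unless $f$ is constant. This proves $(i)$ and the case $k=0$ of $(ii)$. The rest of $(ii)$ follows from Cauchy's formula and Montel's theorem. Part $(iii)$ is the continuity theorem for the integral representation.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Ag} A. Aggarwal, Bulk universality for generalized Wigner matrices with few moments, Probab. Theory Related Fields 173 (2019).
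\bibitem{AF} G. W. Anderson, B. Farrell, Asymptotically liberating sequences of random unitary matrices, Adv. Math. 255 (2014).
\bibitem{BHKY} R. Bauerschmidt, J. Huang, A. Knowles, H.-T. Yau, Bulk eigenvalue statistics for random regular graphs, Ann. Probab. 45 (2017).
\bibitem{BEYY} P. Bourgade, L. Erd\H os, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, Comm. Pure Appl. Math. 69 (2016).
\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics, arXiv:2607.07617.
\bibitem{CMS} C. Cacciapuoti, A. Maltsev, B. Schlein, Bounds for the Stieltjes transform and the density of states of Wigner matrices, Probab. Theory Related Fields 163 (2015).
\bibitem{CKX} C. H. Chan, E. Kung, M. Xiong, Random matrices from linear codes and Wigner's semicircle law, arXiv:1808.09129.
\bibitem{CL} S. Chatterjee, M. Ledoux, An observation about submatrices, Electron. Commun. Probab. 14 (2009).
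\bibitem{ChL} G. Chen, X. Lyu, Tracy--Widom law for sample covariance matrices under quadratic form concentration, arXiv:2610.41416.
\bibitem{EKYY} L. Erd\H os, A. Knowles, H.-T. Yau, J. Yin, Delocalization and diffusion profile for random band matrices, Comm. Math. Phys. 323 (2013).
\bibitem{EKS} L. Erd\H os, T. Kr\"uger, D. Schr\"oder, Random matrices with slow correlation decay, Forum Math. Sigma 7 (2019).
\bibitem{ESY09} L. Erd\H os, B. Schlein, H.-T. Yau, Local semicircle law and complete delocalization for Wigner random matrices, Comm. Math. Phys. 287 (2009).
\bibitem{ESY11} L. Erd\H os, B. Schlein, H.-T. Yau, Universality of random matrices and local relaxation flow, Invent. Math. 185 (2011).
\bibitem{FMPW} Z. Fan, R. Ma, E. Paquette, Z. Wang, Anisotropic local law for non-separable sample covariance matrices, arXiv:2602.17960.
\bibitem{Fa} B. Farrell, Limiting empirical singular value distribution of restrictions of discrete Fourier transform matrices, J. Fourier Anal. Appl. 17 (2011).
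\bibitem{GNT2} F. G\"otze, A. Naumov, A. Tikhomirov, Semicircle law for a class of random matrices with dependent entries, arXiv:1211.0389.
\bibitem{GNT1} F. G\"otze, A. Naumov, A. Tikhomirov, Local semicircle law under moment conditions. Part I: The Stieltjes transform, arXiv preprint (October 2015).
\bibitem{GNT3} F. G\"otze, A. Naumov, A. Tikhomirov, Local semicircle law under fourth moment condition, J. Theoret. Probab. 33 (2020).
\bibitem{GT} F. G\"otze, A. Tikhomirov, Limit theorems for spectra of random matrices with martingale structure, Teor. Veroyatn. Primen. 51 (2006).
\bibitem{HZG} M. Haikin, R. Zamir, M. Gavish, Random subsets of structured deterministic frames have MANOVA spectra, Proc. Natl. Acad. Sci. USA 114 (2017).
\bibitem{HHW} Y. He, J. Huang, X. Wang, Bulk universality of random regular graphs, arXiv:2610.08127.
\bibitem{MM} R. Ma, T. Misiakiewicz, The anisotropic local law for sample covariance matrices under quadratic-form concentration, arXiv:2609.09440.
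\bibitem{MMP} M. Magsino, D. G. Mixon, H. Parshall, Kesten--McKay law for random subensembles of Paley equiangular tight frames, Constr. Approx. 53 (2021).
\bibitem{OAI} OpenAI, GOE bulk universality for fixed-degree random regular graphs, preprint (2026), github.com/openai/math.
\bibitem{SW} P. von Soosten, S. Warzel, Random characteristics for Wigner matrices, arXiv:1906.10677.
\bibitem{TV} T. Tao, V. Vu, Random matrices: universality of local eigenvalue statistics, Acta Math. 206 (2011).
\bibitem{Tr1} J. A. Tropp, Norms of random submatrices and sparse approximation, C. R. Math. Acad. Sci. Paris 346 (2008).
\bibitem{Tr2} J. A. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. 16 (2011).
\bibitem{VV} B. Valk\'o, B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel, Invent. Math. 177 (2009).
\bibitem{YY} H.-T. Yau, J. Yin, Delocalization of one-dimensional random band matrices, arXiv:2501.01718.
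\end{thebibliography}

\end{document}
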